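\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{thm}{Theorem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\Laz}{Laz}
\DeclareMathOperator{\Ell}{Ell}
\DeclareMathOperator{\MGL}{MGL}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\ch}{ch}

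\title{Double point cobordism and flops over an arbitrary field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, over any field, the free abelian group on smooth projective varieties modulo double point degenerations and classical flops is the coefficient ring of Krichever's elliptic genus. This strengthens a theorem of Levine, Yang and Zhao on motivic cobordism with rational coefficients. The main step is to show that the double point cobordism ring of every field is the Lazard ring. The proof uses neither resolution of singularities nor weak factorization.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Quillen \cite{Q} identified the complex cobordism ring with the Lazard ring $\Laz$. Over a field $k$ there are two counterparts of this ring built from smooth varieties. One is the algebraic cobordism ring $\Omega_*(k)$ of Levine and Morel \cite{LM}. The other is the double point cobordism ring $\omega_*(k)$ of Levine and Pandharipande \cite{LP}. It is generated by smooth projective varieties, and its only relations come from degenerations, with smooth total space, into two smooth components meeting transversally. In characteristic zero both rings are isomorphic to $\Laz$. The proofs rely on resolution of singularities and weak factorization, and to our knowledge neither ring has been computed in positive characteristic.

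Krichever's elliptic genus is a homomorphism $\phi:\Laz\to\Q[a_1,a_2,a_3,a_4]$, whose image we denote by $\widetilde\Ell$. Totaro \cite{T} proved that, over $\mathbb C$ and with rational coefficients, its kernel is spanned by differences of classical flops. Wang \cite{W} extended its invariance to $K$-equivalent complex varieties. Levine, Yang and Zhao \cite[Theorem 2]{LYZ} proved Totaro's theorem over any perfect field for the motivic cobordism ring $\MGL^*_\Q(k)$, and treated $SL$-cobordism in \cite{LYZ2}.

By the theorem of Hopkins, Morel and Hoyois \cite{Ho}, a class in $\MGL^*_\Q(k)$ is determined by its Chern numbers. So in positive characteristic the result of \cite{LYZ} says that a variety with zero elliptic genus has the Chern numbers of a rational combination of flops. We show that the variety is in fact related to an integral combination of flops by degenerations. For this we first compute the geometric cobordism rings.

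\begin{thm}[Theorem~\ref{thm:Laz}]\label{thm:1}
Let $k$ be any field. The Chern numbers identify both $\omega_*(k)$ and $\Omega_*(k)$ with $\Laz$.
\end{thm}

Our main theorem is the following.

\begin{thm}[Theorem~\ref{thm:flop}]\label{thm:2}
Let $k$ be any field. The kernel of the elliptic genus $\phi:\omega_*(k)\to\Q[a_1,a_2,a_3,a_4]$ is generated, as an abelian group, by the differences of classical flops. Its image is $\widetilde\Ell$.
\end{thm}

Equivalently, take any additive invariant of smooth projective $k$-varieties, with values in any abelian group. If it satisfies the double point relation and is unchanged by classical flops, then it factors through the elliptic genus. The invariant is not assumed to be a Chern number or to come from a cohomology theory. For perfect $k$ the map $\omega_*(k)_\Q\to\MGL^{-*}_\Q(k)$ is onto, so Theorem~\ref{thm:2} contains the theorem of \cite{LYZ}.

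With rational coefficients we also obtain a presentation of the whole theory.

\begin{thm}[Theorem~\ref{thm:rel}]\label{thm:3}
Let $S$ be a quasi-projective scheme over a field $k$, and assume that $S$ is smooth or that $k$ is perfect. The quotient of $\omega_*(S)_\Q$ by the differences of classical flops over $S$ is the elliptic homology $\CH_*(S)\otimes\Q[a_1,a_2,a_3,a_4]$.
\end{thm}

We do not prove an integral form of Theorem~\ref{thm:3} for general $S$. Nor do we extend Wang's theorem to positive characteristic.

Two recent results are close to Theorem~\ref{thm:1}. Bachmann and Hopkins have proved the Hopkins--Morel theorem without inverting the characteristic (see \cite{Cmp}). The derived cobordism ring of a local ring is computed in \cite[\S2]{JS}, by adapting Quillen's argument. These theories receive a map from $\omega_*$, but their relations come from homotopy theory or from possibly singular derived schemes. Computing them therefore does not bound $\omega_*(k)$.

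The idea of the proof of Theorem~\ref{thm:1} is to show that, in each positive degree, $\omega_*(k)\otimes_{\Laz}\Z$ has finite exponent and is divisible. The bound on the exponent is a form of Riemann--Roch without denominators \cite[\S15.3]{F}. Divisibility by a prime $\ell$ is a geometric form of Quillen's argument with power operations \cite{Q}. We embed the projectivized space of $(\ell-1)$-jets of a variety $X$ in an orbifold, as a divisor whose class is divisible by $\ell$. This can be done even when $\ell$ is the characteristic. For $\ell=2$ in characteristic different from $2$, the divisor is $\PP(T_X)\subset\mathrm{Hilb}^2X$, familiar from Rost's degree formula and Vishik's symmetric operations \cite{V}.

Here is the plan of the paper. In \S\ref{sec:dp} we construct the formal group law of $\omega_*(k)$ in any characteristic. In \S\ref{sec:add} we develop Chern classes modulo its coefficients. Theorem~\ref{thm:1} is proved in \S\ref{sec:ring}. In \S\ref{sec:flop} we deduce Theorem~\ref{thm:2}, using a calculation in $\Laz$ that is independent of the field. Theorem~\ref{thm:3} is proved in \S\ref{sec:rel}.

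\section{Double point cobordism}\label{sec:dp}

\subsection{Definitions and basic relations}

Let $S$ be a quasi-projective $k$-scheme. By an \emph{$S$-manifold} we mean a smooth quasi-projective $k$-scheme of pure dimension, with a projective morphism to $S$. We write $\PP(E)$ for the bundle of lines in $E$. All blow-ups of smooth schemes have smooth centers.

The group $\omega_*(S)$ is generated by $S$-manifolds and graded by dimension, with disjoint union as sum. The relations are as follows \cite{LP}. Let $W$ be an $(S\times\PP^1)$-manifold. Suppose that the fiber $W_\infty$ is a smooth divisor, and that $W_0=W'+W''$ is a sum of two smooth divisors meeting transversally. Any of these may be empty. Then
\begin{equation}\label{eq:dp}
[W_\infty]=[W']+[W'']-[\PP(N\oplus\sO)],
\end{equation}
where $N$ is the normal bundle of $W'\cap W''$ in $W'$. We put $A=\omega_*(k)$. Products make $A$ a ring and $\omega_*(S)$ an $A$-module.

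In every characteristic, \eqref{eq:dp} holds in $\Omega_*$ \cite[\S4.1]{LYZ}, and hence in the twisted Chow theory $\CH_*[\bb]=\CH_*\otimes\Z[b_1,b_2,\dots]$. This gives a map
\[
\vartheta:\omega_*(S)\to\CH_*(S)[\bb],\qquad [f:Y\to S]\mapsto f_*\prod_j(1+b_1x_j+b_2x_j^2+\cdots)^{-1},
\]
where the $x_j$ are the Chern roots of $T_Y$. Over a point, $\vartheta$ records the Chern numbers. The formal group law of $\CH_*[\bb]$ embeds $\Laz$ in $\Z[\bb]$, as the subring generated by projective spaces and Milnor hypersurfaces, and $\Laz_\Q=\Q[\bb]$ \cite[Part II]{Ad}.

The following relations are from \cite{LP}. We recall the proofs to show that they need no hypothesis on $k$.

\begin{lemma}\label{lem:basic}\
\begin{enumerate}
\item For a finite separable extension $k'/k$ we have $[\Spec k']=[k':k]$. Thus $A_0=\Z$.
\item If $Z$ is a smooth closed subscheme of an $S$-manifold $Y$, with normal bundle $N$, then
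\[
[\Bl_ZY]=[Y]+[\PP_{\PP(N)}(\sO(1)\oplus\sO)]-[\PP(N\oplus\sO)].
\]
\item Let $D_1,D_2,D_3$ be smooth divisors on $Y$ with normal crossings and with $D_3\sim D_1+D_2$. Write $D_I=\bigcap_{i\in I}D_i$. Then
\[
[D_3]=[D_1]+[\Bl_{D_{123}}D_2]-[\PP_{D_{12}}(\sO(D_2)\oplus\sO)].
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $f$ be the minimal polynomial of a primitive element, of degree $d\ge2$, and let $g$ be a separable polynomial of degree $d-1$. Apply \eqref{eq:dp} to $f/g:\PP^1\to\PP^1$ and use induction on $d$.

(2) Apply \eqref{eq:dp} to $\Bl_{Z\times0}(Y\times\PP^1)$.

(3) Blow up $D_{13}$. The strict transforms satisfy $\tilde D_1\cong D_1$, $\tilde D_2\cong\Bl_{D_{123}}D_2$ and $\tilde D_3\cong D_3$. Moreover $\tilde D_1\cap\tilde D_3=\emptyset$ and $\tilde D_3\sim\tilde D_1+\tilde D_2$. The base scheme of this pencil is $\tilde D_2\cap\tilde D_3\cong D_{23}$. Blow it up and apply \eqref{eq:dp}.
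\end{proof}

\emph{In the rest of this section and in \S\ref{sec:add}, the field $k$ is infinite.} A line bundle is \emph{very ample} if it defines an immersion into a projective space over $k$. Bertini's theorem holds for such bundles in every characteristic. It fails in general for globally generated bundles, which is why we redo the constructions of \cite{LP}.

Let $L_1,\dots,L_r$ be very ample on an $S$-manifold $Y$, and choose smooth divisors $D_i\in|L_i|$ with normal crossings. The class $[D_1\cap\dots\cap D_r]$ does not depend on the choice. Indeed, we can compare two choices with a general third one, change one divisor at a time, and apply Lemma~\ref{lem:basic}(3) with $D_2=\emptyset$. Introduce a variable $t_L$ of degree $-1$ for each very ample class $L$. We obtain an $A$-linear map
\[
\int_Y:A[t_L]_L\to\omega_*(S),\qquad\int_Yt_{L_1}\cdots t_{L_r}=[D_1\cap\dots\cap D_r].
\]
It kills monomials with more than $\dim Y$ factors, so it extends to power series.

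\begin{lemma}\label{lem:test}
Let $A'$ be an $A$-algebra and let $G\in A'[\![t_1,\dots,t_r]\!]$. Suppose that $\int_YG(t_{L_1},\dots,t_{L_r})=0$ in $A'$ for all smooth projective $Y$ and all very ample $L_i$. Then $G=0$.
\end{lemma}

\begin{proof}
Suppose that $G_d$ is the lowest nonzero form of $G$. Choose $(e_{ij})\in GL_r(\Z)$ with positive entries, for example $e_{ij}=\min(i,j)$. Take $Y=\prod\PP^{n_j}$ with $\sum n_j=d$, and $L_i=\sO(e_{i1},\dots,e_{ir})$. By Lemma~\ref{lem:basic}(1), the integral is the coefficient of $\prod h_j^{n_j}$ in $G_d(\sum_je_{1j}h_j,\dots,\sum_je_{rj}h_j)$. These coefficients cannot all vanish.
\end{proof}

\subsection{Associated bundles}

Let $T=\Gm^r$. A \emph{$T$-variety} will be a smooth projective $T$-scheme $P$ of pure dimension with a linearized ample line bundle. A tuple $\bL=(L_1,\dots,L_r)$ of line bundles on $Y$ defines a $T$-torsor. We write $P(\bL)\to Y$ for the associated bundle with fiber $P$.

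\begin{lemma}\label{lem:univ}
Let $P$ be a $T$-variety.
\begin{enumerate}
\item There is a series $\Phi_P\in A[\![t_1,\dots,t_r]\!]$, homogeneous of degree $\dim P$, such that $[P(\bL)]=\int_Y\Phi_P(t_{L_1},\dots,t_{L_r})$ for all $S$, all $Y$ and all very ample $L_i$.
\item Let $\bL$ be arbitrary, let $H$ be very ample, and let $e_i\in\{0,1\}$. The sequence $j\mapsto[P(L_1\otimes H^{e_1j},\dots,L_r\otimes H^{e_rj})]$ is killed by the $(\dim Y+1)$-st power of the difference operator.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D\subset Y$ be a smooth divisor and put $N=\sO(D)$. Let $\bL'$ be obtained from $\bL$ by replacing $L_i$ with $L_i\otimes N$. Put $W=\Bl_{D\times0}(Y\times\PP^1)$, and let $\mathcal D$ be the strict transform of $D\times\PP^1$. It misses the component $Y$ of $W_0$, and meets the component $\PP(N|_D\oplus\sO)$ in the zero section. Apply \eqref{eq:dp} to the $P$-bundle over $W$ associated with $(L_1,\dots,L_i(\mathcal D),\dots,L_r)$. We get
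\begin{equation}\label{eq:rec}
[P(\bL')]-[P(\bL)]=[P^+(\bL|_D,N|_D)]-[P^-(\bL|_D,N|_D)].
\end{equation}
Here $P^\pm$ are $(T\times\Gm)$-varieties that depend only on $P$ and $i$. Each is a $P$-bundle over $\PP^1$. Assertion (2) follows by induction on $\dim Y$, taking $D\in|H|$.

For (1), pass from the trivial tuple to $\bL$ one entry at a time, using $D_i\in|L_i|$. By \eqref{eq:rec},
\[
[P(\bL)]=[P][Y]+\sum_i\big([P_i^+(\bL|_{D_i})]-[P_i^-(\bL|_{D_i})]\big),
\]
with $T$-varieties $P_i^\pm$ that depend only on $P$ and $i$. The recursion $\Phi_P=[P]+\sum_it_i(\Phi_{P_i^+}-\Phi_{P_i^-})$ defines all the series $\Phi_P$ simultaneously, order by order in the $t_i$. The formula follows by induction on $\dim Y$.
\end{proof}

\subsection{The formal group law}

In Lemma~\ref{lem:basic}(3), put $L_i=\sO(D_i)$. The normal bundle of $D_{123}$ in $D_2$ is $L_1\oplus(L_1\otimes L_2)$. So parts (2) and (3) of that lemma give
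\begin{equation}\label{eq:ext}
[D_3]=[D_1]+[D_2]-[\PP^1(L_2)|_{D_{12}}]+[P'(L_1,L_2)|_{D_{123}}]-[P''(L_1,L_2)|_{D_{123}}]
\end{equation}
for two fixed $\Gm^2$-surfaces $P'$ and $P''$. Put $\Phi=\Phi_{\PP^1}$, a series in one variable, and $\Xi=\Phi_{P'}-\Phi_{P''}$. Define
\begin{equation}\label{eq:F}
F(t_1,t_2)=\frac{t_1+t_2-t_1t_2\Phi(t_2)}{1-t_1t_2\Xi(t_1,t_2)}.
\end{equation}
The construction of $F$ commutes with extension of the field $k$.

\begin{prop}\label{prop:fgl}
The series $F$ is a formal group law over $A$. The composite of its classifying map $\Laz\to A$ with $A\to\Omega_*(k)$, or with $\vartheta:A\to\Z[\bb]$, is the standard map.
\end{prop}

\begin{proof}
Let $Y$ be smooth and projective. Let $\mathcal H$ be the quotient of $A[t_L]_L$ by the ideal of all $\alpha$ such that $\int_Y\alpha\beta=0$ for every $\beta$. Each $t_L$ is nilpotent in $\mathcal H$. Apply \eqref{eq:ext} and Lemma~\ref{lem:univ}(1) to the complete intersections in $Y$. This shows that $t_{L\otimes M}=F(t_L,t_M)$ in $\mathcal H$ for very ample $L$ and $M$. By Lemma~\ref{lem:test}, $F$ is commutative and associative. Clearly $F(t,0)=t$.

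The formal group law of $\Omega_*$ also computes the class of a smooth member of $|L\otimes M|$. So it is the image of $F$, by Lemma~\ref{lem:test} again. The same applies to $\CH_*[\bb]$.
\end{proof}

\section{The additive quotient}\label{sec:add}

Let $\fa=\Laz_{>0}\cdot A$, and put
\[
\bar\omega_*(S)=\omega_*(S)/\fa\,\omega_*(S),\qquad\bar A=A/\fa.
\]
Throughout this section $Y$ is an $S$-manifold and all classes lie in $\bar\omega_*(S)$.

\subsection{Divisors}

We have $F\equiv t_1+t_2$ modulo $\fa$, and the very ample classes generate $\Pic Y$. Hence $\int_Y$ induces a linear map
\[
\int_Y:\Sym^*\Pic Y\to\bar\omega_*(S).
\]
Lemma~\ref{lem:univ} has the following consequence, in which $P_2$ may be empty:
\begin{equation}\label{eq:allL}
\text{if $\Phi_{P_1}\equiv\Phi_{P_2}$ modulo $\fa$, then $[P_1(\bL)]=[P_2(\bL)]$ for every $\bL$.}
\end{equation}
Indeed, twist all the $L_i$ by $H^j$. The difference of the two classes vanishes for $j\gg0$ by part (1), and therefore for $j=0$ by part (2).

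\begin{prop}\label{prop:sect}
Let $D\subset Y$ be any smooth divisor, and let $\alpha\in\Sym^*\Pic Y$. Then $\int_D\alpha=\int_YD\cdot\alpha$.
\end{prop}

\begin{proof}
By \eqref{eq:F}, we have $\Phi(t_2)\equiv(t_1+t_2)\Xi(t_1,t_2)$ modulo $\fa$. Setting $t_1=-t_2$ gives $\Phi\equiv0$, and then $\Xi\equiv0$. By \eqref{eq:allL}, the relation \eqref{eq:ext} becomes $[D_3]=[D_1]+[D_2]$, with no positivity assumption. Take $D_1=D$, and take $D_2$ and $D_3$ very ample and general. This proves the case $\alpha=1$. For a monomial $\alpha$ in very ample classes, apply that case to a general complete intersection. Such monomials span $\Sym^*\Pic Y$.
\end{proof}

\subsection{Toric bundles and blow-ups}

Let $P$ be a smooth projective toric variety with split torus $T=\Gm^d$, and let $\pi:P(\bL)\to Y$ be an associated bundle. A ray $\rho$ of the fan, with primitive generator $v_\rho$, gives a divisor $D_\rho\subset P(\bL)$. A character $\chi$ gives a line bundle $L_\chi$ on $Y$. With a suitable sign convention,
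\begin{equation}\label{eq:lin}
\sum_\rho\langle\chi,v_\rho\rangle D_\rho=\pi^*L_\chi\quad\text{in }\Pic P(\bL).
\end{equation}

\begin{prop}\label{prop:toric}\
\begin{enumerate}
\item If $d>0$, then $[P(\bL)]=0$.
\item If $\alpha$ is a form of degree $d$ in the $D_\rho$ and in classes from $\Pic Y$, then $\int_{P(\bL)}\alpha=\deg(\alpha|_P)\,[Y]$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Suppose that the $L_i$ are very ample, and choose $\chi$ with $L_\chi=L_1$. By Proposition~\ref{prop:sect} and \eqref{eq:lin},
\[
\int_Yt_{L_1}\Phi_P(t_{L_1},\dots,t_{L_d})=\int_{P(\bL)}\pi^*L_1=\sum_\rho\langle\chi,v_\rho\rangle[D_\rho].
\]
For $d=1$ the right side is $[Y]-[Y]$. For $d>1$ it vanishes by induction on $d$. Lemma~\ref{lem:test} gives $t_1\Phi_P\equiv0$ modulo $\fa$. Hence $\Phi_P\equiv0$, and \eqref{eq:allL} applies.

(2) We may assume that $\alpha$ is a monomial. If the $D_\rho$ occurring in it have empty intersection, both sides vanish. Suppose that they meet and that one of them is repeated. Choose $\chi$ with value $1$ on its ray and $0$ on the other rays that occur. Then \eqref{eq:lin} replaces one repeated factor by a class from $Y$ and by divisors that do not yet occur. So we may assume that no $D_\rho$ is repeated.

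The integral is now $\int_{P_0(\bL)}\pi^*\beta$, where $P_0\subset P$ is an orbit closure and $\deg\beta=\dim P_0$. If $P_0$ is a point, both sides are $[Y]$. Otherwise the integral is a combination of $P_0$-bundles over complete intersections in $Y$, and both sides vanish by (1).
\end{proof}

We split vector bundles by blowing up, as in \cite{Kl}. A sufficiently positive twist of a vector bundle $E$ has a finite-dimensional space of sections that generates its $1$-jets. By a dimension count, a general section is then transversal to the zero section, in any characteristic. On the blow-up of its zero scheme, $E$ has a line subbundle. Thus finitely many given bundles acquire complete flags after a sequence of blow-ups.

A filtered bundle and its associated graded bundle are the restrictions to $\infty$ and $0$ of a bundle on $Y\times\PP^1$. To see this, glue the Rees bundle over $\A^1$ to the constant family over $\PP^1\setminus0$.

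\begin{prop}\label{prop:blow}
Let $\alpha\in\Sym^*\Pic Y$.
\begin{enumerate}
\item If $E$ has rank at least $2$, then $\int_{\PP(E)}\alpha=0$.
\item If $\tilde Y\to Y$ is a blow-up, then $\int_{\tilde Y}\alpha=\int_Y\alpha$.
\end{enumerate}
\end{prop}

\begin{proof}
Cutting $Y$ by general very ample divisors and using Proposition~\ref{prop:sect}, we reduce both assertions to $\alpha=1$.

We show by induction on $\dim Y$ that $[Q]=0$ for every fiber product $Q=\PP(E)\times_Y\PP(E_1)\times_Y\dots\times_Y\PP(E_s)$. Blowing up $Y$ along $Z$ blows up $Q$ along $Q|_Z$. By Lemma~\ref{lem:basic}(2), this changes $[Q]$ by a toric $\PP^1$-bundle and by $Q|_Z\times_Z\PP(N\oplus\sO)$. The first vanishes by Proposition~\ref{prop:toric}, and the second by induction. So we may assume that $E$ has a complete flag, and then, by \eqref{eq:dp}, that it is split. Now $Q$ is a toric bundle over the product of the other factors, so $[Q]=0$.

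This proves (1). Assertion (2) follows from (1) and Lemma~\ref{lem:basic}(2).
\end{proof}

\subsection{Chern classes}

Let $E_1,\dots,E_s$ be vector bundles on $Y$, not necessarily distinct, of ranks $r_i>0$. Let $\xi_i$ be the class of $\sO_{\PP(E_i)}(1)$. We define integrals of Segre classes by
\[
\int_Ys_{j_1}(E_1)\cdots s_{j_s}(E_s)\,\alpha:=\int_{\PP(E_1)\times_Y\dots\times_Y\PP(E_s)}\xi_1^{r_1-1+j_1}\cdots\xi_s^{r_s-1+j_s}\,\alpha,
\]
and integrals of polynomials in Chern classes by putting $c(E)=s(E)^{-1}$. Propositions~\ref{prop:sect} and~\ref{prop:blow} extend at once to these integrands.

Suppose that $E$ has a flag $0=F_0\subset\dots\subset F_r=E$ with line bundle quotients $L_i$. The divisor $\PP(F_{i-1})\subset\PP(F_i)$ has class $\xi+L_i$. Hence every multiple of $\prod_j(\xi+L_j)$ integrates to zero on $\PP(E)$. Also
\[
\int_{\PP(E)}\alpha\prod_{j>i}(\xi+L_j)=\int_{\PP(F_i)}\alpha,
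\]
which equals $\int_Y\alpha$ for $i=1$ and vanishes for $i>1$. These relations determine all the integrals $\int_{\PP(E)}\xi^j\alpha$, exactly as in the Chow ring. They show that our integrals are obtained by substituting $\prod(1+L_i)$ for $c(E)$.

Consequently an integral can be computed on any sequence of blow-ups on which the bundles have complete flags, using any such flags. All identities that follow from the splitting principle therefore hold under the integral sign. In particular, the power sum $p_j=j!\ch_j$ of the Chern roots is defined and additive on $K_0(Y)$. It obeys the usual rules for tensor products, exterior powers and Adams operations.

\begin{prop}\label{prop:RR}
Let $X\subset Y$ be a smooth closed subscheme of codimension $c\ge1$.
\begin{enumerate}
\item If $X$ is the zero scheme of a section of a bundle $E$ of rank $c$, then $\int_Yc_c(E)=[X]$.
\item In general, $\int_Yp_c([\sO_X])=c!\,[X]$.
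\end{enumerate}
\end{prop}

\begin{proof}
Let $N$ be the normal bundle of $X$.

(1) On $\Bl_XY$, with exceptional divisor $D=\PP(N)$, the section makes $\sO(D)$ a subbundle of $E$. Hence
\[
\int_Yc_c(E)=\int_{\PP(N)}c_{c-1}(N/\sO(-1))=\sum_i\int_{\PP(N)}c_i(N)\,\xi^{c-1-i}=[X].
\]

(2) Let $W=\Bl_{X\times0}(Y\times\PP^1)$, and let $x\in K_0(W)$ be the class of the structure sheaf of the strict transform of $X\times\PP^1$. On $W$ we have $Y\times\infty\sim\Bl_XY+\PP(N\oplus\sO)$. The restrictions of $x$ to these three divisors are $[\sO_X]$, $0$ and $\lambda_{-1}(N(1)^\vee)$. The last equality is the Koszul resolution of the zero section. By Proposition~\ref{prop:sect},
\[
\int_Yp_c([\sO_X])=\int_{\PP(N\oplus\sO)}p_c\big(\lambda_{-1}(N(1)^\vee)\big)=c!\int_{\PP(N\oplus\sO)}c_c(N(1)).
\]
Now apply (1).
\end{proof}

\section{The double point cobordism ring}\label{sec:ring}

\subsection{Statement and reduction}

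\begin{theorem}[Theorem~\ref{thm:1}]\label{thm:Laz}
For every field $k$, the maps $\omega_*(k)\to\Z[\bb]$ and $\Omega_*(k)\to\Z[\bb]$ are injective with image $\Laz$.
\end{theorem}

The main point is the following divisibility statement.

\begin{prop}\label{prop:div}
Let $k$ be infinite, let $n\ge1$, and let $\ell$ be any prime. Then $\bar A_n=\ell\bar A_n$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:Laz}, given the proposition]
Suppose first that $k$ is infinite. A smooth projective $X$ of dimension $n\ge1$ embeds in $\PP^{2n+1}$ by general projection. The group $K_0(\PP^{2n+1})$ is spanned by the bundles $\sO(j)$. So Proposition~\ref{prop:RR}(2) shows that $(n+1)!\,[X]$ is a multiple of $[\PP^n]$ in $\bar A_n$. This class is zero by Proposition~\ref{prop:toric}(1). Thus $\bar A_n$ is killed by $(n+1)!$. It is also divisible, so it vanishes.

By induction on the degree, $\Laz\to A$ is surjective. Proposition~\ref{prop:fgl} now gives the assertion for $\omega_*(k)$. The $\Laz$-module $\Omega_*(k)$ is generated by first Chern class operators applied to smooth projective varieties. The formal group law reduces these operators to those of very ample bundles, and Bertini's theorem removes them. Hence $\Laz\to\Omega_*(k)$ is surjective as well.

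Now let $k$ be finite. By base change, both maps take values in $\Laz$. They are onto, because projective spaces and Milnor hypersurfaces exist over $k$. Let $x$ lie in the kernel of either map, and let $q$ be a prime. Then $x$ vanishes over the $\Z_q$-extension of $k$. Only finitely many relations are involved, so $x$ vanishes over a finite subextension $k'$. Restricting scalars, we get $[\Spec k']\cdot x=0$. By Lemma~\ref{lem:basic}(1), a power of $q$ kills $x$. Taking $q=2$ and $q=3$ gives $x=0$.
\end{proof}

It remains to prove Proposition~\ref{prop:div}. We fix $n$, $\ell$ and an infinite field $k$, and put
\[
m=(\ell-1)!,\qquad r=n+2.
\]

\subsection{Integrals on singular schemes}

Call $(Z,B)$ \emph{admissible} if $Z$ is a projective $k$-scheme of pure dimension $n+e$, the subset $B$ is closed of codimension at least $n+2$, and $Z\setminus B$ is smooth.

Given very ample $L_1,\dots,L_e$ on $Z$, choose divisors $D_i\in|L_i|$ that are smooth with normal crossings off $B$, and whose partial intersections meet $B$ properly. Any $e-1$ of them intersect in a smooth projective $(n+1)$-fold disjoint from $B$. Apply Proposition~\ref{prop:sect} to these $(n+1)$-folds, changing one divisor at a time. It follows that $[D_1\cap\dots\cap D_e]\in\bar A_n$ is independent of the choices and additive in each $L_i$. This defines
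\[
\int_Z:\Sym^e\Pic Z\to\bar A_n.
\]

We need two properties. First, let $Z'$ be the zero scheme of a section of a line bundle $L$, and suppose that $(Z',B\cap Z')$ is admissible of dimension $n+e-1$. Then
\begin{equation}\label{eq:sect2}
\int_{Z'}\alpha=\int_ZL\cdot\alpha.
\end{equation}
Second, let $\tilde Z\to Z$ be a birational morphism, with $\tilde Z$ smooth and projective, that is an isomorphism over $Z\setminus B$. Then
\begin{equation}\label{eq:res}
\int_{\tilde Z}\alpha=\int_Z\alpha.
\end{equation}
It suffices to check both for monomials $\alpha$ in very ample classes on $Z$. Then \eqref{eq:sect2} is Proposition~\ref{prop:sect} on a general complete intersection of dimension $n+1$. For \eqref{eq:res}, the scheme $D_1\cap\dots\cap D_e$ misses $B$. So it is also the zero scheme of a section of $\bigoplus L_i$ on $\tilde Z$, and Proposition~\ref{prop:RR}(1) applies.

\subsection{Weighted bundles}

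Call a smooth $\Gm$-scheme $V$ of pure dimension \emph{almost free} if its stabilizer group schemes lie in $\mu_m$ and it has a projective quotient. By the latter we mean an invariant affine morphism $q:V\to Y$, with $Y$ projective and $\sO_Y=(q_*\sO_V)^{\Gm}$. All orbits are then closed, and locally on $Y$ there is an invertible function of weight $m$ on $V$.

To move the singularities of the quotient into high codimension, we use a device of Kresch and Vistoli \cite{KV}. Let $\Gm$ act on $\PP^{2r-1}$ with weight $1$ on the coordinates $u_1,\dots,u_r$ and weight $0$ on $v_1,\dots,v_r$. Put
\[
Z(V)=(V\times\PP^{2r-1})/\Gm=\Proj_Y\big(q_*\sO_V[u,v]\big)^{\Gm}.
\]
This is a projective scheme. Let $B$ be the image of $\{u=0\}\cup\{v=0\}$, which has codimension $r$. Off $B$ the action is free, so the quotient is smooth there and all equivariant line bundles descend to it. Thus $(Z(V),B)$ is admissible.

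The functions of weight $m$ define a line bundle $\xi$ on all of $Z(V)$. The invariant sections of $\sO_{\PP^{2r-1}}(m)$ define a second line bundle $\eta$.

Let $X$ be smooth and projective of dimension $n$. A \emph{weighted bundle} over $X$ is a $\Gm$-scheme $C\to X$ that is Zariski locally isomorphic to $X\times\A^d$, with fixed weights $1=w_1\le\dots\le w_d<\ell$. The transition functions need not be linear. The complement $C^\circ$ of the zero section is almost free, with quotient $\Proj_X\sO_C$.

\begin{lemma}\label{lem:weighted}
For every weighted bundle $C\to X$ we have
\[
\int_{Z(C^\circ)}\xi^{d-1}\eta^{2r-1}=\delta\,[X],\qquad\text{where }\ \delta=\frac{m^{d+2r-2}}{w_1\cdots w_d}.
\]
\end{lemma}

\begin{proof}
The scheme $Z=Z(C^\circ)$ is a locally trivial fibration over $X$. Its fiber $P$ is a projective toric variety. It maps to the weighted projective space $\PP(w_1,\dots,w_d)$ with general fiber $\PP^{2r-1}$, so $\xi^{d-1}\eta^{2r-1}$ has degree $\delta$ on $P$.

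By \eqref{eq:sect2}, the integral is constant in a family of weighted bundles over $X\times\PP^1$. Take the deformation of $C$ to the normal cone of its zero section, and extend it over $\infty$ by the constant family. This reduces us to the case where $C$ is a graded vector bundle.

Next let $X'\to X$ be the blow-up along $X_0$, and put $Z'=Z\times_XX'$. Choose general very ample divisors $D_1,\dots,D_e$ on $Z$. Off $B$, their intersections are transversal to $Z|_{X_0}$. Their pull-backs meet the preimage of $B$ properly, since they move without base points. So the successive intersections of the pull-backs are admissible, and the last one is a blow-up of $D_1\cap\dots\cap D_e$. By \eqref{eq:sect2} and Proposition~\ref{prop:blow}, we get $\int_{Z'}\alpha=\int_Z\alpha$ for all $\alpha$, and also $[X']=[X]$.

We may therefore assume that the graded pieces of $C$ have complete flags, and, after another deformation, that they are split. Then $Z$ is associated with a torsor under the torus of $P$. Choose a projective toric resolution of $P$ that is an isomorphism over the smooth locus. The lemma follows from \eqref{eq:res} and Proposition~\ref{prop:toric}(2).
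\end{proof}

\subsection{The space of jets}

Let $J$ be the scheme of maps $\Spec k[z]/(z^\ell)\to X$, on which $\Gm$ acts by rescaling $z$. In \'etale coordinates a jet is a polynomial $x_0+x_1z+\dots+x_{\ell-1}z^{\ell-1}$. So $J\to X$ is a weighted bundle, in which each of the weights $1,\dots,\ell-1$ occurs $n$ times. The open subscheme $J^\circ$ consists of the nonconstant jets.

\begin{lemma}\label{lem:jets}
Suppose that $k$ has characteristic $\ell$, or contains a primitive $\ell$-th root of unity $\zeta$. Then $J^\circ$ is an invariant divisor in an almost free $\Gm$-scheme $V$, such that $\sO_V(J^\circ)$ is the $\ell$-th power of an equivariant line bundle.
\end{lemma}

\begin{proof}
\emph{The case $\zeta\in k$.} Let $U\to\A^1=\Spec k[y]$ be the scheme of maps $\gamma:\{z^\ell=y\}\to X$. It is the Weil restriction of $X\times\A^1$ along $z\mapsto z^\ell$, so it exists and is smooth and separated over $\A^1$ \cite[\S7.6]{BLR}. Rescaling $z$ gives a $\Gm$-action for which $y$ has weight $-\ell$.

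Let $V\subset U$ be the complement of the constant maps. Then $J^\circ$ is the divisor of $y$, so its equivariant class is divisible by $\ell$. Where $y\ne0$, a stabilizer lies in $\mu_\ell$. This group permutes the roots of $z^\ell=y$ transitively, so it fixes no nonconstant map. Thus all stabilizers on $V$ lie in $\mu_m$.

It remains to construct the quotient. Let $U'$ and $V'$ be the base changes under $y=s^\ell$, where $s$ has weight $-1$. Evaluation at the points $z=\zeta^js$ defines an invariant morphism $U'\to X^\ell$. The sets $X_0^\ell$, with $X_0\subset X$ affine and open, cover $X^\ell$. The preimage of $X_0^\ell$ is the affine scheme of maps into $X_0$. Its coordinate ring is generated by $s$ and by the functions $g_i$ of weight $i$ defined by
\[
g(\gamma(z))=\sum_{i=0}^{\ell-1}g_iz^i,\qquad g\in\sO(X_0).
\]

The invariants are generated by the products $g_is^i$. These are linear combinations of the functions $g(\gamma(\zeta^js))$, so they come from $X_0^\ell$. The common zeros of the functions of positive weight are the constant maps. Hence $V'/\Gm$ is the $\Proj$ over $X^\ell$ of the algebra of functions of nonnegative weight, and it is projective. Its quotient by $s\mapsto\zeta s$ is a projective quotient of $V$.

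\emph{The case of characteristic $\ell$.} The group scheme $G=\alpha_\ell\rtimes\Gm$ acts on $\PP^1$ by $z\mapsto\lambda z+c$, preserving the subscheme $z^\ell=0$. So it acts on $J^\circ$. At a geometric point $\gamma$, the element $(bz+c)\partial_z$ of its Lie algebra gives, up to sign, the tangent vector $(bz+c)\gamma'(z)$. If $\gamma$ is nonconstant, then $\gamma'=\sum ix_iz^{i-1}$ vanishes to order at most $\ell-2$. Hence this tangent vector is nonzero unless $b=c=0$. All stabilizers in $G$ are therefore \'etale. In particular $\alpha_\ell$ acts freely.

Put $V=(J^\circ\times\PP^1)/\alpha_\ell$. It is smooth, because it has a faithfully flat cover by a smooth scheme. The stabilizers of $\Gm$ on $V$ are the images of the stabilizers of $G$ on $J^\circ\times\PP^1$. The latter are reduced, so they lie in $\Gm$, and hence in $\mu_m$.

The scheme $Y'=(J^\circ\times\PP^1)/\Gm$ is projective, by the construction of $Z(J^\circ)$ with $r$ replaced by $1$. The $G$-invariant functions form a sheaf of $k$-subalgebras of $\sO_{Y'}$ containing all $\ell$-th powers. They define a quotient of $V$ that is finite over the Frobenius twist of $Y'$, and so is projective. Thus $V$ is almost free.

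The rational function $z^\ell$ on the second factor descends to $V$, and its weight is divisible by $\ell$. Its divisor of zeros is $(J^\circ\times\alpha_\ell)/\alpha_\ell=J^\circ$. The point $\infty$ is fixed by $G$, so $J^\circ\times\infty$ descends to an invariant Cartier divisor $\Sigma$ on $V$. The divisor of poles is $\ell\Sigma$. Hence $\sO_V(J^\circ)$ is the $\ell$-th power of a twist of $\sO_V(\Sigma)$ by a character.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:div}]
Let $X$ be smooth and projective of dimension $n$. Suppose first that $k$ is as in Lemma~\ref{lem:jets}. Then $Z(J^\circ)$ is a closed subscheme of $Z(V)$.

Let $\alpha$ be a product of $\dim Z(V)-n-1$ very ample classes on $Z(V)$. General members cut out a smooth projective $(n+1)$-fold $Y$ that misses $B$ and meets $Z(J^\circ)$ in a smooth divisor $D$. Equivariant line bundles descend off $B$, so $\sO_Y(D)\cong M^{\otimes\ell}$ for some line bundle $M$. By Proposition~\ref{prop:sect},
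\[
\int_{Z(J^\circ)}\alpha=[D]=\ell\int_YM\in\ell\bar A_n.
\]
By linearity, the integral of $\xi^{d-1}\eta^{2r-1}$ also lies in $\ell\bar A_n$. Lemma~\ref{lem:weighted} gives $\delta[X]\in\ell\bar A_n$. The integer $\delta$ is prime to $\ell$, so $[X]\in\ell\bar A_n$.

In the remaining case, apply this over $k'=k(\zeta)$. Restriction of scalars $\omega_*(k')\to\omega_*(k)$ is $A$-linear, and $F$ commutes with extension of scalars. So restriction passes to the additive quotients, and gives $[k':k]\,[X]\in\ell\bar A_n$. The degree $[k':k]$ is prime to $\ell$.
\end{proof}

\section{Flops in the cobordism ring}\label{sec:flop}

\subsection{Classical flops}

A \emph{classical flop} is a pair of small resolutions $X_1\to Y\leftarrow X_2$ of the following kind \cite[\S4.1]{LYZ}. The singular locus $Z$ of $Y$ is smooth, and along it $Y$ is Zariski locally the product of $Z$ with a threefold node. There are bundles $E_1,E_2$ of rank two on $Z$ such that the exceptional loci are $\PP(E_1)$ and $\PP(E_2)$, with normal bundles $E_2(-1)$ and $E_1(-1)$. Blowing up these loci gives the same variety. The flop is \emph{over $S$} if $Y$ is projective over $S$; when $S$ is not mentioned it is $\Spec k$.

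Every triple $(Z,E_1,E_2)$ occurs. Indeed, $\PP_{\PP(E_1)}(E_2(-1)\oplus\sO)$ and $\PP_{\PP(E_2)}(E_1(-1)\oplus\sO)$ are the two small resolutions of the quadric cone of decomposable tensors in $\PP((E_1\otimes E_2)\oplus\sO)$.

In this section $F$ is the universal formal group law. We use two results of \cite{LYZ}.
\begin{enumerate}
\item[(a)] The graded map $\phi:\Laz\to\Q[a_1,a_2,a_3,a_4]$, where $\deg a_i=i$, is onto after tensoring with $\Q$. It kills differences of classical flops \cite[Propositions 4.5 and 5.2]{LYZ}. For imperfect $k$ the last assertion follows by base change.
\item[(b)] Let $v_1,v_2$ and $v_3,v_4$ be the Chern roots of $E_1$ and $E_2$. Then $[X_1]-[X_2]$ is the push-forward from $Z$ of the power series
\begin{align*}
\Psi={}&\sum_{(i,j)=(1,2),(2,1)}\frac1{(v_j-_Fv_i)(v_3+_Fv_i)(v_4+_Fv_i)}\\
&-\sum_{(i,j)=(3,4),(4,3)}\frac1{(v_j-_Fv_i)(v_1+_Fv_i)(v_2+_Fv_i)},
\end{align*}
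which has coefficients in $\Laz$ \cite[Proposition 4.3]{LYZ}. The proof uses only Lemma~\ref{lem:basic}(2) and Quillen's formula for projective bundles. So it holds in $\CH_*[\bb]$, for flops over any $S$.
\end{enumerate}

\begin{theorem}[Theorem~\ref{thm:2}]\label{thm:flop}
Let $k$ be any field, and let $I\subset\omega_*(k)$ be the subgroup generated by the differences of classical flops. Then $\phi$ induces an isomorphism $\omega_*(k)/I\cong\widetilde\Ell$.
\end{theorem}

Given Theorem~\ref{thm:Laz}, this reduces to an algebraic statement, which we prove for lack of a reference.

\begin{prop}\label{prop:alg}
The coefficients of $\Psi$ generate the ideal $\ker\phi\subset\Laz$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:flop}, given the proposition]
Identify $\omega_*(k)$ with $\Laz$. The product of a classical flop with a smooth projective variety is a classical flop, so $I$ is an ideal. By (a), it lies in $\ker\phi$.

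Take $Z=\PP^{n_1}\times\dots\times\PP^{n_4}$. Let $E_1$ be the sum of the first two hyperplane bundles, and $E_2$ the sum of the last two. By (b),
\[
[X_1]-[X_2]=\sum_{j_i\le n_i}\Psi_{j_1j_2j_3j_4}\prod_i[\PP^{n_i-j_i}].
\]
By induction on $\sum n_i$, all coefficients of $\Psi$ lie in $I$. The proposition now gives $I=\ker\phi$.
\end{proof}

\subsection{The calculation in the Lazard ring}

We prove Proposition~\ref{prop:alg}. Let $R$ be the quotient of $\Laz$ by the coefficients of $\Psi$. We have just seen, without using the proposition, that these coefficients lie in $I\subset\ker\phi$. So $\phi$ factors through $R$.

By (a) and a comparison of ranks, $\phi$ is injective on $\Laz_j$ for $j\le4$. Hence $R$ is torsion-free in degrees at most $4$. The same is true of $R'=R[\sigma]$, where $\sigma$ is a variable of degree $1$. We work over $R'$, and give the formal variables $u,v$ degree $-1$.

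\subsubsection{A module of Laurent series}

For $g\in R'(\!(u)\!)$ put $\bar g(u)=g(-_Fu)$, and let $g'$ be its derivative under the invariant derivation $\partial_2F(u,0)\,d/du$. Let $\Res g$ be the residue of $g\,du/\partial_2F(u,0)$. Put $f=1/u$ and expand
\[
f(u+_Fv)=\sum_{i\ge0}f_i(u)v^i.
\]
Then $f_i$ has leading term $(-1)^iu^{-i-1}$, and $f_1=f'$. The $R'$-span $M$ of the $f_i$ is a complement to $R'[\![u]\!]$. It is stable under the derivation, because differentiating $f(u+_Fv)$ in $u$ or in $v$ gives the same result.

Summing over the poles in $u$, we find, already over $\Laz$, that
\begin{align*}
\Res f(u+_Fv_1)f(v_3-_Fu)&=0,\\
\Res f(u+_Fv_1)f(u+_Fv_2)f(v_3-_Fu)f(v_4-_Fu)&=\Psi.
\end{align*}
A nonzero element of $R'[\![u]\!]$ is never orthogonal to $\bar M$ for the pairing $\Res(gh)$. So the first identity shows that $\bar M^\perp=M$. The second then shows that $M\bar M$ lies in the ring
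\[
\mathcal E=\{g\in R'(\!(u)\!):gM\subset M\}.
\]
If $g\in\mathcal E\cap uR'[\![u]\!]$, then $gf\in M\cap R'[\![u]\!]$, and so $g=0$.

\subsubsection{The cubic equation}

Define
\[
x=-f\bar f=u^{-2}+\cdots,\qquad w=\sigma-f'/f=u^{-1}+\cdots.
\]
The series $x$, $x(w+\bar w)$ and $xw\bar w$ lie in $M\bar M$ and are fixed by the involution $g\mapsto\bar g$. If a fixed series has leading term $cu^{-j}$ with $j$ odd, then $2c=0$. Since $R'$ has no torsion in degrees at most $4$, we can remove the polar and constant terms of the last two series by subtracting polynomials in $x$. What remains lies in $\mathcal E\cap uR'[\![u]\!]=0$. Hence there are $\alpha_i\in R'_i$ with
\[
x(w+\bar w)=\alpha_1x+\alpha_3,\qquad xw\bar w=-x^2+\alpha_2x+\alpha_4.
\]
Eliminating $\bar w$, we obtain
\begin{equation}\label{eq:cubic}
xw^2-(\alpha_1x+\alpha_3)w-x^2+\alpha_2x+\alpha_4=0.
\end{equation}

We claim that
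\begin{equation}\label{eq:wprime}
w'=w^2-2x-\alpha_1w+\alpha_2.
\end{equation}
As $f''\in M$, the series $f''-2xf$ is a linear combination of $f$ and $f'$. So the two sides of \eqref{eq:wprime} differ by $c_1w+c_2$, with $c_i\in R'_i$. We also have $x'=x(\bar w-w)=\alpha_1x+\alpha_3-2xw$. Differentiating \eqref{eq:cubic} therefore gives $x'(c_1w+c_2)=0$. The leading term of $x'$ is $-2u^{-3}$, so $c_1=0$, and then $c_2=0$.

Let $\Lambda\subset R'$ be the subring generated by $\alpha_1,\dots,\alpha_4$. Use $t=1/w$ as a new coordinate, and write $x=X(t)/t^2$. Then $X(0)=1$, and \eqref{eq:cubic} reads
\[
X^2-(1-\alpha_1t+\alpha_2t^2)X+\alpha_3t^3-\alpha_4t^4=0.
\]
By Hensel's lemma, $X\in\Lambda[\![t]\!]$. By \eqref{eq:wprime}, it follows that $t'\in1+t\Lambda[\![t]\!]$.

\subsubsection{The addition formula}

Since $\bar x=x$, the power series $u^2v^2(x(u)-x(v))$ is divisible by $u+_Fv$. Thus
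\[
K=f(u+_Fv)\,(x(u)-x(v))
\]
lies in $u^{-2}v^{-2}R'[\![u,v]\!]$. Its coefficients with respect to $v$ lie in $M$, because $x\in\mathcal E$. They have poles of order at most two, so they lie in $R'f+R'f'$. By antisymmetry the same holds with $u$ and $v$ exchanged.

So $K$ is a combination of the four products of $f(u)$ or $f'(u)$ with $f(v)$ or $f'(v)$. The coefficients have degree at most $1$, so they are determined by antisymmetry and the leading terms. We find
\[
K=f(u)f'(v)-f'(u)f(v)=f(u)f(v)\,(w(u)-w(v)).
\]
This is the type of addition formula that defines Buchstaber's formal group laws, whose coefficient ring is studied in \cite{BU}.

Write $s=t(v)$ and $u=t\,e(t)$, where $e(t)=\sum_{j\ge0}e_jt^j$ with $e_0=1$ and $e_j\in R'_j$. The addition formula becomes
\begin{equation}\label{eq:add}
u+_Fv=e(t)e(s)\,C(t,s),\qquad C=\frac{s^2X(t)-t^2X(s)}{s-t}\in\Lambda[\![t,s]\!].
\end{equation}
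Let $G(t,s)=t(u+_Fv)$ be the group law in the coordinate $t$. Take the logarithmic derivative of \eqref{eq:add} in the first variable, and use $u'/u=w-\sigma$. This gives
\[
\frac CG=\frac{1-t'}{t}\,C+t'\,\frac{\partial C}{\partial t}.
\]
The right side is a unit in $\Lambda[\![t,s]\!]$, since $C=t+s+\cdots$. So $G$ and $G/C$ have coefficients in $\Lambda$. By \eqref{eq:add},
\[
e(t)e(s)=e(G(t,s))\cdot G/C.
\]

Comparing coefficients, we see that $\sum_j\Lambda e_j$ is a subring of $R'$. It contains the coefficients of $G$ and of the coordinate change $u=te(t)$. Hence it contains the coefficients of $F$, which generate $R$. It also contains $\sigma$, because $e_1$ is the constant term of $w$ and so lies in $\sigma+R$. Therefore
\[
R'=\sum_{j\ge0}\Lambda e_j.
\]

Thus $R'_d$ is generated as an abelian group by the monomials $\alpha_1^{i_1}\cdots\alpha_4^{i_4}e_j$ of degree $d$. Their number is the dimension of $\Q[a_1,\dots,a_4,\sigma]_d$, and their images span this space by (a). So these images are linearly independent. Hence $R'\to\Q[a_1,\dots,a_4,\sigma]$ is injective, and Proposition~\ref{prop:alg} follows.\qed

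\section{Elliptic homology with rational coefficients}\label{sec:rel}

Composing $\vartheta$ with $\phi_\Q:\Q[\bb]=\Laz_\Q\to\Q[a_1,\dots,a_4]$ gives the elliptic class
\[
\phi_S:\omega_*(S)_\Q\to\CH_*(S)\otimes\Q[a_1,a_2,a_3,a_4].
\]
For $S$ smooth over a perfect field, the target is, up to indexing, the theory $\widetilde\Ell{}^*_\Q(S)$ of \cite[\S\S2.5 and 3.1]{LYZ}.

\begin{theorem}[Theorem~\ref{thm:3}]\label{thm:rel}
Let $S$ be quasi-projective over $k$, with $S$ smooth or $k$ perfect. Then $\vartheta:\omega_*(S)_\Q\to\CH_*(S)_\Q[\bb]$ is an isomorphism. The map $\phi_S$ is onto, and its kernel is spanned by the differences of classical flops over $S$.
\end{theorem}

\begin{proof}
For the first assertion we may assume that $k$ is infinite, by extension and restriction of scalars as in the proof of Theorem~\ref{thm:Laz}. The map $\vartheta$ is a homomorphism of nonnegatively graded $\Laz_\Q$-modules, and its target is free. By the graded Nakayama lemma, it is enough to show that the cycle map $\bar\omega_*(S)_\Q\to\CH_*(S)_\Q$ is bijective.

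Suppose that $S$ is smooth and connected. Embed a given $S$-manifold $Y$ in $S\times\PP^N$, with codimension $c\ge1$. By Proposition~\ref{prop:RR}, we have $[Y]=\int_{S\times\PP^N}\ch_c([\sO_Y])$. The group $K_0(S\times\PP^N)$ is spanned by the classes $x\otimes\sO(j)$ with $x\in K_0(S)$. By Propositions~\ref{prop:sect} and~\ref{prop:blow}, $[Y]$ is therefore a combination of classes $\int_S\ch_i(x)$.

Such a class depends only on the component of $x$ in the Adams eigenspace $K_0(S)^{(i)}_\Q$. So $\bar\omega_*(S)_\Q$ vanishes above degree $\dim S$, and the first map in
\[
K_0(S)_\Q^{(i)}\longrightarrow\bar\omega_{\dim S-i}(S)_\Q\longrightarrow\CH^i(S)_\Q
\]
is onto. The composite is $\ch_i$, which is bijective by Grothendieck--Riemann--Roch \cite[Example 15.2.16]{F}. This settles the smooth case.

Now let $k$ be perfect and $S$ arbitrary. For a subvariety $Z\subset S$, choose a projective alteration $Z'\to Z$ with $Z'$ smooth \cite{dJ}, and put
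\[
\gamma(Z)=[Z']/\deg(Z'/Z)\in\bar\omega_*(S)_\Q.
\]
Two such alterations are dominated by a third. By the smooth case, $\gamma(Z)$ is thus independent of the choice.

Let $f:Y\to S$ be a connected $S$-manifold. Some smooth alteration of $Y$ maps to a smooth alteration $Z'$ of $f(Y)$. The smooth case for $Y$ and for $Z'$ then shows that $[Y]=\gamma(f_*[Y])$. In particular $\gamma$ is onto. Applying this to alterations of the subvarieties of $Y$, we see that $\gamma(f_*z)$, for any cycle $z$ on $Y$, is the push-forward of the class of $z$ in $\CH_*(Y)_\Q=\bar\omega_*(Y)_\Q$.

A positive multiple of any principal divisor on a subvariety of $S$ is the push-forward of a principal divisor on a smooth alteration. So $\gamma$ descends to $\CH_*(S)_\Q$. It is then a surjective section of the cycle map, which proves the first assertion.

It follows that $\phi_S$ is onto, with kernel $(\ker\phi)\cdot\omega_*(S)_\Q$. By Theorem~\ref{thm:flop}, this kernel is spanned by the classes $([X_1]-[X_2])\cdot[Y]$, where $X_1,X_2$ are related by a classical flop over $k$ and $Y$ is an $S$-manifold. These are differences of classical flops over $S$. Conversely, $\phi_S$ kills every such difference, by (b) of \S\ref{sec:flop} and Proposition~\ref{prop:alg}.
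\end{proof}

\end{document}
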